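\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fp}{\mathfrak p}
\newcommand{\bH}{\mathbf H}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cE}{\mathcal E}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dep}{\operatorname{dep}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\dd}{\,\mathrm d}

\title[Reconnecting geodesics and first homology]{Reconnecting Geodesics and the Size of First Homology in Higher Rank}
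\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a simple Lie group of real rank $r\ge2$. We prove that every lattice $\Gamma<G$ of large covolume $V$ satisfies
\[
\log|H_1(\Gamma;\Z)|\ll_G V^{1/(2r)}(\log V)^{1/r}.
\]
The same bound holds in semisimple groups under a uniform spectral gap, and in particular in congruence towers. We deduce that the congruence kernel has finite abelianization for many arithmetic groups of type $A$, including all those of higher rank that come from quaternion algebras. For these groups the order of the first homology of a principal congruence subgroup is comparable to its covolume.
\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a connected semisimple Lie group with trivial centre and no compact factors, and let $X=G/K$ be its symmetric space. Assume that the real rank $r$ is at least two. By a theorem of Margulis, the group $H_1(\Gamma;\Z)$ is finite for every irreducible lattice $\Gamma<G$. We bound its order in terms of
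\[
V(\Gamma)=2+\vol(\Gamma\backslash X).
\]

Slutsky \cite{Sl} recently proved that $\log|H_1(\Gamma;\Z)|=o(V)$ along Benjamini--Schramm convergent sequences of torsion-free irreducible lattices. In cocompact congruence towers he obtained the bound $O\bigl(V(\log V)^{(1-r)/2}(\log\log V)^2\bigr)$. Our main result saves a power of the volume.

\begin{theorem}\label{thm:simple}
If $G$ is simple, there is a constant $C_G$ such that every lattice $\Gamma<G$ satisfies
\[
\log|H_1(\Gamma;\Z)|\le C_G\,V(\Gamma)^{1/(2r)}\bigl(\log V(\Gamma)\bigr)^{1/r}.
\]
\end{theorem}

The lattice may be nonuniform or have torsion, and nothing is assumed about its injectivity radius. The same bound follows for $\dim H_1(\Gamma;\mathbb F_p)\cdot\log p$, uniformly in $p$.

Say that a family $\mathcal F$ of lattices has a \emph{uniform spectral gap} if no simple factor of $G$ has almost invariant vectors in $\bigoplus_{\Gamma\in\mathcal F}L^2_0(\Gamma\backslash G)$. This holds for the family of all irreducible lattices when every factor of $G$ has property~(T). For arbitrary $G$, it holds for the congruence subgroups of a fixed irreducible arithmetic lattice, by Clozel's theorem \cite{Cl}. Thus Theorem~\ref{thm:simple} is a special case of the following.

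\begin{theorem}\label{thm:gap}
Let $\mathcal F$ have a uniform spectral gap. There is a constant $C=C(G,\mathcal F)$ such that, for every $\Gamma\in\mathcal F$,
\[
\log|H_1(\Gamma;\Z)|\le C\,V(\Gamma)^{1/(2r)}\bigl(\log V(\Gamma)\bigr)^{1/r}.
\]
\end{theorem}

Serre's congruence subgroup conjecture predicts that, among the finite-index subgroups of a fixed lattice, $|H_1|$ itself grows at most polynomially; see \cite[\S5.1]{AGN}. The conjecture is known for most groups, but it is open for anisotropic groups defined by division algebras, even quaternion algebras \cite{PR10,Ra}. For many of these groups, the exponent $1/(2r)$ is small enough to give the predicted growth in congruence towers.

Let $\bH$ be an absolutely almost simple, simply connected group of type $A_{n-1}$ over a number field $k$, and put $r=\sum_{v\mid\infty}\operatorname{rank}_{k_v}\bH$. For a compact open subgroup $U<\bH(\mathbb A_f)$, put $\Gamma_U=\bH(k)\cap U$. Abelianizations of profinite groups are taken in the topological sense.

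\begin{theorem}\label{thm:sharp}
Suppose that $2r>n+1$ and that the Margulis--Platonov conjecture holds for $\bH(k)$. Then the congruence kernel of $\bH$ has finite abelianization. Consequently, there is a constant $C_\bH$ such that
\[
|U^\ab|\le|H_1(\Gamma_U;\Z)|\le C_\bH|U^\ab|
\]
for every $U$. In particular, the principal congruence subgroups satisfy
\[
|H_1(\Gamma(\mathfrak n);\Z)|\asymp\vol(\Gamma(\mathfrak n)\backslash X).
\]
\end{theorem}

The Margulis--Platonov conjecture is a theorem for inner forms \cite[\S3.5]{PR10}, and a proof for all groups is given in the recent preprint \cite{OA}. Without using that preprint, Theorem~\ref{thm:sharp} covers every commensurability class of irreducible lattices in $\mathrm{PSL}_2(\R)^a\times\mathrm{PSL}_2(\mathbb C)^b$ with $a+b\ge2$. It also covers $\SL_1(\mathcal D)$ for every division algebra $\mathcal D$ of degree $n\ge4$ that splits at an archimedean place.

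We now recall earlier work. The growth of torsion in congruence towers is the subject of the conjectures of Bergeron and Venkatesh \cite{BV}. Before \cite{Sl}, sublinear bounds were proved for right-angled lattices by Ab\'ert, Gelander and Nikolov \cite{AGN}, and for nonuniform arithmetic lattices, also in higher degrees, by Ab\'ert, Bergeron, Fr\k{a}czyk and Gaboriau \cite{ABFG}. Fr\k{a}czyk, Mellick and Wilkens \cite{FMW} proved that the number of generators is sublinear. The closest method to ours is Fr\k{a}czyk's proof that mod-$2$ homology is sublinear \cite{Fr}. The idea of moving geodesics within their flats until they meet, and then reconnecting them, comes from that paper. We use it as an identity between averages, which needs only mixing.

Our results have limits. If a factor of $G$ lacks property~(T), we do not know the spectral gap hypothesis for noncongruence lattices, so that case of \cite[Theorem~1.1]{Sl} is not superseded. We do not prove the polynomial bound in general. For instance, cocompact lattices in $\SL_3(\R)$ have $2r=n+1$, and for them we obtain only Theorem~\ref{thm:simple}. We prove nothing about generators, higher homology, or nonabelian quotients of the congruence kernel.

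\medskip\noindent\textbf{Overview of the proof.}
Take two independent random geodesic segments of length about $D$. Let $\Lambda$ be the expected length of a shortest representative of the sum of their homology classes. For very large $D$ this sum is equidistributed, so $\Lambda$ detects the diameter of $H_1$.

Each segment can be moved through a flat region of volume about $D^r$, so there are about $D^{2r}/V$ places at which the two can be made to cross. Exchanging their ends at a crossing changes their lengths and preserves the total homology class. By mixing, the number of crossings has relative fluctuation about $V^{1/2}D^{-r}$. The derivative of $\Lambda$ is therefore at most this quantity times the fluctuation of the shortest length. A cutting argument replaces the second factor by $\log D$. The resulting bound is integrable at infinity because $r\ge2$, so $\Lambda$ essentially stops growing at $D=(V^{1/2}\log V)^{1/r}$.

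Theorem~\ref{thm:sharp} then follows by the method of Sarnak and Xue \cite{SX}. A noncongruence class that is not invariant under a local group generates a large representation of a finite group of Lie type, and Theorem~\ref{thm:gap} leaves no room for it.

\medskip\noindent\textbf{Organization of the paper.}
Section~\ref{sec:prelim} collects facts on mixing and the thin part. Section~\ref{sec:length} defines $\Lambda$. Section~\ref{sec:cut} contains the cutting argument, and Section~\ref{sec:cross} the estimate for crossings. We prove Theorem~\ref{thm:gap} in Section~\ref{sec:exchange} and Theorem~\ref{thm:sharp} in Section~\ref{sec:congruence}.

\section{Preliminaries}\label{sec:prelim}

Let $o\in X$ be the point fixed by $K$, and put $|g|=d(o,go)$ and $d_G=\dim G$. Fix a left-invariant Riemannian metric on $G$, and with it a Haar measure. Fix a Cartan subspace $\fa$ and a set of simple roots. Let $M$ be the centralizer of $\fa$ in $K$, let $N^\pm$ be the corresponding unipotent groups, and write $a_v=\exp v$. For dominant $v$, conjugation $n\mapsto a_{-v}na_v$ contracts $N^+$ and $n\mapsto a_vna_{-v}$ contracts $N^-$, at a rate exponential in the least value of a simple root at $v$. On the open \emph{big cell} $N^-M\exp(\fa)N^+$ we have smooth coordinates
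\[
h=n^-(h)\,m(h)\,a_{\sigma(h)}\,n^+(h).
\]

Until Section~\ref{sec:congruence}, $\Gamma$ belongs to a family $\mathcal F$ with a uniform spectral gap. Let $\mu$ be the invariant probability measure on $Y=\Gamma\backslash G$. Put $V=\max\{\vol Y,V_*\}$, where $V_*$ is a sufficiently large constant. Implied constants and the constants $c,C>0$ depend only on $G$, $\mathcal F$ and auxiliary choices independent of $\Gamma$. They do not depend on $V_*$.

\subsection{Mixing}

Write $\pi(g)F(y)=F(yg)$. For a function on $G$, $Y$ or $Y^2$, let $\|F\|_{C^l}$ and $S_l(F)$ be the largest sup norm and the largest $L^2$ norm of its derivatives of order at most $l$ along a fixed basis of left-invariant vector fields.

\begin{lemma}\label{lem:mix}
There are $\kappa>0$ and $l\ge1$ such that, for $F,F'\in L^2_0(Y)$,
\[
|\langle\pi(g)F,F'\rangle|\ll e^{-\kappa|g|}S_l(F)S_l(F').
\]
For $K$-invariant functions, $S_l$ may be replaced by the $L^2$ norm. For $F,F'\in L^2_0(Y)\otimes L^2_0(Y)$ and $(g_1,g_2)\in G^2$, the same bound holds with $e^{-\kappa|g_1|-\kappa|g_2|}$.
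\end{lemma}

\begin{proof}
Let $\Delta$ be one plus the nonnegative Casimir operator of $K$. By \cite[Theorem~3.4]{KM}, a uniform spectral gap gives $\kappa>0$ and an integer $b$ such that $\Delta^{-b}\pi(g)\Delta^{-b}$ has norm $O(e^{-\kappa|g|})$ on $L^2_0(Y)$. Take $l=4b$, and use the tensor product of two such operators for the last assertion.
\end{proof}

\subsection{The thin part}

For $y=\Gamma g$, let $\iota(y)$ be the largest $\varepsilon\le1$ such that $g^{-1}\Gamma g$ meets the open $\varepsilon$-ball about the identity trivially. Gelander, Levit and Margulis \cite[Theorem~1.2]{GLM} proved that, for some $\delta=\delta(G)>0$,
\begin{equation}\label{eq:thin}
\mu\{\iota<\varepsilon\}\ll\varepsilon^\delta .
\end{equation}
The bound $\|\operatorname{Ad}h\|\ll e^{C|h|}$ and a packing argument give
\begin{equation}\label{eq:count}
\iota(yh)\gg e^{-C|h|}\iota(y),\qquad
\#\{h:yh=y',\ |h|\le t\}\ll e^{Ct}\iota(y)^{-d_G}.
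\end{equation}
By \eqref{eq:thin}, we may conjugate $\Gamma$ so that $\iota\gg1$ at the identity coset. Define the \emph{depth} $\dep(\Gamma g)=d(go,\Gamma o)$.

\begin{lemma}\label{lem:depth}
We have $\|\dep\|_2\ll\log V$.
\end{lemma}

\begin{proof}
The sets $E=\{\dep<1\}$ and $E_t=\{\dep>t\}$ are $K$-invariant, and $\mu(E)\gg1/V$. If $|g|=t-1$, then $Eg$ misses $E_t$. Lemma~\ref{lem:mix} gives $\mu(E)\mu(E_t)\ll e^{-2\kappa t}$, so $\mu(E_t)\ll Ve^{-2\kappa t}$.
\end{proof}

\subsection{Kernels}

For a bounded function $\omega(y,h)$ on $Y\times G$ that vanishes for $h$ outside a compact set, put
\[
k_\omega(y,y')=\vol(Y)\sum_{h:\,yh=y'}\omega(y,h).
\]
Unfolding gives
\begin{equation}\label{eq:unfold}
\int_Y k_\omega(y,y')F(y')\dd\mu(y')=\int_G\omega(y,h)F(yh)\dd h .
\end{equation}
If $\omega=\nu(h)$ is smooth and supported in the unit ball, then \eqref{eq:count} and the inequality $\|\cdot\|_2^2\le\|\cdot\|_1\|\cdot\|_\infty$ give
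\begin{equation}\label{eq:sob}
S_l\bigl(k_\nu(y,\cdot)\bigr)\ll V^{1/2}\iota(y)^{-d_G/2}\|\nu\|_{C^l}.
\end{equation}
From now on, $\nu$ is a fixed smooth probability density on $G$, supported in a small neighbourhood of the identity inside the big cell.

\section{Lengths of homology classes}\label{sec:length}

Let $\chi\colon\Gamma\to A$ be a surjection onto a finite abelian group. Put
\[
\ell(\lambda)=\min\{|\gamma|:\chi(\gamma)=\lambda\},\qquad R=\max_A\ell+\log V .
\]
The function $\ell$ is symmetric and subadditive, and $\log|A|\ll R$ by \eqref{eq:count}. Our aim is to bound $R$.

Choose a measurable fundamental domain for $\Gamma$ in $G$ inside $\{g:|g|=\dep(\Gamma g)\}$. Let $\beta\colon G\to A$ take the value $\chi(\gamma)$ on its translate by $\gamma$. Define the cocycle
\[
\tau(\Gamma g,h)=\beta(gh)-\beta(g).
\]
The triangle inequality gives
\begin{equation}\label{eq:cocycle}
\ell(\tau(y,h))\le|h|+\dep(y)+\dep(yh).
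\end{equation}

We need a Lipschitz version of the length of a sum of two classes. For $p_1,q_1,p_2,q_2\in G$, let $\Phi(p_1,q_1,p_2,q_2)$ be the minimum over $\gamma_i,\gamma_i'\in\Gamma$ of
\[
\ell\bigl(\chi(\gamma_1')-\chi(\gamma_1)+\chi(\gamma_2')-\chi(\gamma_2)\bigr)
+\sum_{i=1}^2\bigl(d(p_io,\gamma_io)+d(q_io,\gamma_i'o)\bigr).
\]
This is a $1$-Lipschitz function of each of the four points $p_io,q_io\in X$. It is unchanged if one pair $(p_i,q_i)$ is translated by an element of $\Gamma$. Since $A$ is abelian,
\begin{equation}\label{eq:symmetry}
\Phi(p_1,q_1,p_2,q_2)=\Phi(p_1,q_2,p_2,q_1).
\end{equation}
Moreover,
\begin{equation}\label{eq:compare}
\bigl|\Phi-\ell\bigl(\beta(q_1)-\beta(p_1)+\beta(q_2)-\beta(p_2)\bigr)\bigr|
\le\sum_{i=1}^2\bigl(\dep(\Gamma p_i)+\dep(\Gamma q_i)\bigr).
\end{equation}
For the upper bound on $\Phi$, use the nearest orbit points that define $\beta$. For the lower bound, use $\ell(\chi(\gamma)-\beta(g))\le d(go,\gamma o)+\dep(\Gamma g)$.

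For $v=(v_1,v_2)\in\fa^2$, put
\[
\Phi_v(\Gamma g_1,\Gamma g_2)=\Phi(g_1,g_1a_{v_1},g_2,g_2a_{v_2}),\qquad
\Lambda(v)=\int_{Y^2}\Phi_v\dd\mu^2 .
\]

\begin{lemma}\label{lem:Lambda}
The function $\Lambda$ is Lipschitz, $\Lambda(v)\le\|\Phi_v\|_2\ll R$, and $\Lambda(v)\ll|v|+\log V$. Uniformly in $v_2$,
\[
\liminf_{|v_1|\to\infty}\Lambda(v)\ge R/2-O(\log V).
\]
\end{lemma}

\begin{proof}
The Lipschitz property is inherited from $\Phi$. The upper bounds follow from \eqref{eq:cocycle}, \eqref{eq:compare} and Lemma~\ref{lem:depth}.

The spectral gap implies that $\Gamma$ is irreducible, and hence so is $\ker\chi$. By the Howe--Moore theorem, $G$ is mixing on $\ker\chi\backslash G$. The level sets of $\beta$ in this space have equal measure, so the law of $\tau(y,a_{v_1})$ tends to the uniform law on $A$. Finally, averaging $\ell(\lambda_0)\le\ell(\lambda)+\ell(\lambda_0-\lambda)$ over $\lambda$ shows that the mean of $\ell$ is at least half its maximum. Now apply \eqref{eq:compare}.
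\end{proof}

\section{Cutting a geodesic}\label{sec:cut}

Remove a piece of logarithmic length from a random geodesic. We show that the two remaining parts say almost nothing about the position in $Y$ of certain distant points of its flat.

Fix a simple root $\alpha$ and a small constant $\eta\in(0,1/2)$, to be chosen below in terms of $G$, $\kappa$ and $l$. Let
\[
\cW=\{w\in\fa:-2\eta<\alpha(w)<-\eta,\ \ 1<\alpha'(w)<2\text{ for all simple }\alpha'\ne\alpha\}.
\]
We always assume $D\ge V^{1/(2r)}$. Thus $V\le D^{2r}$, and $D$ exceeds any prescribed constant.

\begin{proposition}\label{prop:cut}
Fix $B\ge1$. There is a random element $g$ of the big cell, with $n^\pm(g)$ bounded and $|\sigma(g)|\ll\log D$, that has the following property. Let $z\in Y$ be uniform and independent of $g$, and put $z'=zg$. Then
\[
\E\,\Bigl|\E\bigl[F(z\,n^-(g)\,a_w)\bigm|z,z'\bigr]\Bigr|\ll D^{-B}\|F\|_{C^l}
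\]
for every $w\in D\cW$ and every real function $F$ on $Y$ of mean zero.
\end{proposition}

\begin{proof}
Assume $\|F\|_{C^l}=1$. Let $L=B'\log D$, where the large constant $B'$ is chosen at the end. Fix a regular dominant unit vector $v_0$, and put $a=a_{Lv_0}$. Take $g=h_1ah_2$, where $h_1,h_2$ are independent with density $\nu$. The density $\varphi$ of $g$ satisfies $\|\varphi\|_{C^1}\ll1$. We have
\[
g=n^-(h_1)\,m(h_1)\,a_{\sigma(h_1)}\,a\,\tilde h,\qquad \tilde h=a^{-1}n^+(h_1)a\,h_2,
\]
and $\tilde h$ is within $O(e^{-cL})$ of $h_2$. Hence $g$ lies in the big cell, $n^-(g)$ is bounded, $n^+(g)=n^+(\tilde h)$, and $\sigma(g)=Lv_0+O(1)$. Also, $m$, $\sigma$ and $n^+$ have bounded left-invariant derivatives on the support of $\varphi$.

Write $N^+=N_\alpha\ltimes N'$, where $N_\alpha$ corresponds to the positive multiples of $\alpha$ and $N'$ to the other positive roots. Let $n_\alpha(g)$ be the projection of $n^+(g)$ to $N_\alpha$. Write $w=w_1+w_2$, where $\alpha(w_1)=0$ and the other simple roots vanish on $w_2$. Then $|w_2|\ll\eta D$, and $|w_1|\gg D$ because $r\ge2$, with constants independent of $\eta$. Put
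\[
t(g)=\bigl(m(g)a_{\sigma(g)}n_\alpha(g)\bigr)^{-1}a_{w_2}.
\]
We have $zn^-(g)=z'\bigl(m(g)a_{\sigma(g)}n^+(g)\bigr)^{-1}$. For small $\eta$, every root of $N'$ is at least $D/2$ at $w$. Since $a_{w_1}$ centralizes $M\exp(\fa)N_\alpha$, it follows that
\[
F(zn^-(g)a_w)=F\bigl(z'a_{w_1}t(g)\bigr)+O(e^{-D/3}).
\]

For $z,z',x\in Y$, define
\[
P_z(z',x)=\vol(Y)\sum_{g:\,zg=z'}\varphi(g)F\bigl(x\,t(g)\bigr).
\]
The pair $(z,z')$ has density $k_\varphi$, and given this pair the law of $g$ is proportional to $\varphi$. So the expectation to be estimated is
\[
\iint|P_z(z',z'a_{w_1})|\dd\mu(z')\dd\mu(z)+O(e^{-D/3}).
\]
As $|P_z|\le k_\varphi$, the points with $\iota(z)<D^{-B/\delta}$ contribute $O(D^{-B})$, by \eqref{eq:thin}. Fix any other $z$, and put $\Theta=P_z^2$. By Cauchy--Schwarz, it suffices to prove
\begin{equation}\label{eq:goal}
\int\Theta(z',z'a_{w_1})\dd\mu(z')\ll D^{-2B}.
\end{equation}

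\emph{Step 1: separating the variables.}
By \eqref{eq:count}, the sum defining $P_z$ has at most $D^C$ nonzero terms, and it has none unless $\iota(z')\ge D^{-C}$. Here $C$ may depend on $B$ and $B'$. We have $|t(g)|\ll\eta D+L$. Hence the first derivatives of $\Theta$ in $z'$, and its derivatives of order at most $l$ in $x$, are at most $e^{C_1\eta D}$, where $C_1$ depends only on $G$ and $l$.

Let $\nu'$ be a smooth probability density on the ball of radius $\varrho=e^{-2C_1\eta D}$ in $G$, with $\|\nu'\|_{C^l}\ll\varrho^{-d_G-l}$. Replace $z'$ by $z'h$, average over $h$, and use the Lipschitz bound in the first variable. This gives
\[
\int\Theta(z',z'a_{w_1})\dd\mu(z')=\iint\nu'(h)\,\Theta(z',z'ha_{w_1})\dd h\dd\mu(z')+O(e^{-C_1\eta D}).
\]
By \eqref{eq:unfold}, \eqref{eq:sob} and Lemma~\ref{lem:mix}, the integral over $h$ equals
\[
\int\Theta(z',x)\dd\mu(x)+O\bigl(e^{-\kappa|w_1|}e^{C_1\eta D}D^C\varrho^{-d_G-l}\bigr).
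\]
Fix $\eta$ so small that this error is $O(e^{-cD})$. It remains to bound $\iint\Theta\dd\mu^2$.

\emph{Step 2: the second moment.}
By Lemma~\ref{lem:mix},
\begin{equation}\label{eq:pairs}
\int\Theta(z',x)\dd\mu(x)\ll\vol(Y)^2\sum_{zg=z\tilde g=z'}\varphi(g)\varphi(\tilde g)\,e^{-\kappa|t(g)^{-1}t(\tilde g)|},
\end{equation}
and
\[
|t(g)^{-1}t(\tilde g)|\ge\bigl|a_{-w_2}\,n_\alpha(g)n_\alpha(\tilde g)^{-1}a_{w_2}\bigr|-O(L).
\]
Put $\zeta=D^{-2B}$. The map $\operatorname{Ad}(a_{-w_2})$ expands the Lie algebra of $N_\alpha$ by at least $e^{\eta D}$. So if $n_\alpha(g)$ and $n_\alpha(\tilde g)$ are at distance at least $\zeta$, then $|t(g)^{-1}t(\tilde g)|\gg D$. These pairs contribute $O(e^{-cD})$ to \eqref{eq:pairs}.

For the other pairs, let $j=\dim N_\alpha$, and cover the bounded range of $n_\alpha(g)$ by $O(\zeta^{-j})$ balls of radius $\zeta$. For the $i$-th ball choose a smooth function $0\le f_i\le1$, equal to one on the concentric ball of radius $3\zeta$ and supported in that of radius $4\zeta$, with $\|f_i\|_{C^l}\ll\zeta^{-l}$. Put
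\[
\nu_i(h)=\nu(h)f_i(n_\alpha(h)),\qquad \varphi_i=\nu*\delta_a*\nu_i .
\]
For large $B'$, the point $n_\alpha(g)$ is within $\zeta$ of $n_\alpha(h_2)$. Thus $\varphi_i(g)=\varphi(g)$ whenever $n_\alpha(g)$ lies in the concentric ball of radius $2\zeta$. The remaining pairs therefore contribute $O\bigl(\sum_ik_{\varphi_i}(z,z')^2\bigr)$ to \eqref{eq:pairs}.

The mean of $k_{\varphi_i}(z,\cdot)$ is $\int\nu_i\ll\zeta^j$. For real $F'\in L^2_0(Y)$, Lemma~\ref{lem:mix} and \eqref{eq:sob} give
\[
|\langle k_{\varphi_i}(z,\cdot),F'\rangle|
=|\langle k_\nu(z,\cdot),\pi(a)\pi(\nu_i)F'\rangle|
\ll e^{-\kappa L}V^{1/2}\iota(z)^{-d_G/2}\zeta^{-l}\|F'\|_2 .
\]
The factor $V^{1/2}\iota(z)^{-d_G/2}\zeta^{-l}$ is bounded by a power of $D$ that does not depend on $B'$. We can thus choose $B'$ so that $\|k_{\varphi_i}(z,\cdot)\|_2\ll\zeta^j$. Then $\sum_i\|k_{\varphi_i}(z,\cdot)\|_2^2\ll\zeta^j\le D^{-2B}$, which proves \eqref{eq:goal}.
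\end{proof}

\section{Crossings of random flats}\label{sec:cross}

Let $u\in\fa$ be the vector on which all simple roots equal $3$. Let $\mathcal T\subset\fa$ be the open box on which all simple roots lie between $1$ and $2$. Put
\[
\cU=(u+\cW)\times\mathcal T\times(u+\cW)\times\mathcal T\subset\fa^4 .
\]
For $x=(s_1,t_1,s_2,t_2)\in\fa^4$, write $v(x)=(s_1+t_1,s_2+t_2)$. If $x\in D\cU$, then every simple root is at least $D$ on each coordinate of $x$, and $s_1+t_1-Du$ is dominant. Define
\[
\Phi^x(\Gamma g,h)=\Phi(ga_{-s_1},ga_{t_1},gha_{-s_2},gha_{t_2}).
\]
For bounded $h$, this describes two segments whose flats pass near each other at the positions $s_1$ and $s_2$.

We count only crossings in the thick part. Let $\varepsilon>0$ be at most a small constant, with $\varepsilon^{-d_G}\le D^2$. Put
\[
\theta(y)=\int\mathbf 1_{\{\iota\ge\varepsilon\}}(yh)\nu(h)\dd h,\qquad\bar\theta=\int\theta\dd\mu .
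\]
By \eqref{eq:thin} and \eqref{eq:count}, we have $\iota\gg\varepsilon$ on the support of $\theta$, and
\[
\bar\theta\ge1/2,\qquad\|\theta\|_{C^l}\ll1,\qquad S_l(\theta-\bar\theta)\ll\varepsilon^{\delta/2}.
\]
Our error term is
\[
\cE=(V\varepsilon^{-d_G})^{1/2}D^{-r}\log D+R\,\varepsilon^{\delta/2}D^{-r/2}+RD^{-2}.
\]
The next proposition says that conditioning on a crossing hardly changes the expected length of the homology class.

\begin{proposition}\label{prop:cross}
Fix a compact set $\Omega_0\subset G$ and a smooth map $\jmath$ from a neighbourhood of $\Omega_0$ to $G$. Let $b_x$, for $x\in D\cU$, be a measurable family of real smooth functions supported in $\Omega_0$, with $\|b_x\|_{C^l}\ll1$. Put $\omega_x(y,h)=\theta(y\jmath(h))b_x(h)$. Then
\[
D^{-4r}\int_{D\cU}\int_Y\int_G\omega_x\Phi^x\dd h\dd\mu\dd x
=\bar\theta D^{-4r}\int_{D\cU}\Bigl(\int_G b_x\Bigr)\Lambda(v(x))\dd x+O(\cE).
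\]
\end{proposition}

\begin{proof}
Put $k_x=k_{\omega_x}$. By \eqref{eq:unfold} and the invariance of $\mu$,
\[
\int_Y\int_G\omega_x\Phi^x\dd h\dd\mu=\int_{Y^2}k_x(y_1a_{s_1},y_2a_{s_2})\,\Phi_{v(x)}(y_1,y_2)\dd\mu^2 .
\]
Decompose the kernel orthogonally as
\[
k_x(y_1,y_2)=\bar\theta\int b_x+k_x^1(y_1)+k_x^2(y_2)+k_x^0(y_1,y_2),
\]
with $k^1_x,k^2_x\in L^2_0$ and $k^0_x\in L^2_0\otimes L^2_0$. The constant gives the main term. Explicitly,
\[
k^1_x(y)=\int\bigl(\theta(y\jmath(h))-\bar\theta\bigr)b_x(h)\dd h,\qquad
k^2_x(y)=\int\bigl(\theta(yh^{-1}\jmath(h))-\bar\theta\bigr)b_x(h)\dd h,
\]
so both have $S_l$ norm $O(\varepsilon^{\delta/2})$. Each derivative of $k_x$ of order at most $l$ is the kernel of a bounded function supported in $\{\iota\gg\varepsilon\}\times\Omega_0$. It therefore has $L^1$ norm $O(1)$ and, by \eqref{eq:count}, sup norm $O(V\varepsilon^{-d_G})$. Hence
\begin{equation}\label{eq:k0}
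S_l(k^0_x)^2\ll V\varepsilon^{-d_G},\qquad\|k^0_x\|_{C^l}\ll V\varepsilon^{-d_G}\le D^{2r+2}.
\end{equation}

Use $v=v(x)$ and $s=(s_1,s_2)$ as coordinates on $D\cU$. Each ranges over a set of measure $O(D^{2r})$. Fix $v$, and for $i=0,1,2$ put
\[
Z_i(y_1,y_2)=D^{-2r}\int k^i_x(y_1a_{s_1},y_2a_{s_2})\dd s .
\]
It suffices to show that $\langle Z_i,\Phi_v\rangle=O(\cE)$. Expanding the square and applying Lemma~\ref{lem:mix} gives
\[
\|Z_0\|_2^2\ll D^{-4r}V\varepsilon^{-d_G}\iint e^{-\kappa|s_1-s_1'|-\kappa|s_2-s_2'|}\dd s\dd s'\ll V\varepsilon^{-d_G}D^{-2r}.
\]
In the same way, $\|Z_i\|_2^2\ll\varepsilon^\delta D^{-r}$ for $i=1,2$. Since $\|\Phi_v\|_2\ll R$, this settles $Z_1$ and $Z_2$.

For $Z_0$, take $z,g,z'$ from Proposition~\ref{prop:cut} with $B=2r+5$, and let $y_2$ be uniform and independent of them. The point $y_1=zn^-(g)a_{-Du}$ is uniform and independent of $y_2$. Put $v_1'=v_1-Du$ and
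\[
\Psi=\min\Bigl\{C_2D,\ \ell\bigl(\tau(za_{-Du},a_{Du})+\tau(z',a_{v_1'})+\tau(y_2,a_{v_2})\bigr)\Bigr\},
\]
where $C_2$ is a constant with $C_2D\ge|Du|+|v_1'|+|v_2|$. We claim that
\begin{equation}\label{eq:Psi}
\|\Phi_v(y_1,y_2)-\Psi\|_2\ll\log D .
\end{equation}
Write $z=\Gamma g_0$. Since $u$ is dominant, the initial point $g_0n^-(g)a_{-Du}o$ of the first segment is within $O(1)$ of $g_0a_{-Du}o$. Since $v_1'$ is dominant, its terminal point
\[
g_0n^-(g)a_{v_1'}o=g_0g\,n^+(g)^{-1}a_{v_1'}a_{-\sigma(g)}o
\]
is within $O(\log D)$ of $g_0ga_{v_1'}o$. Move the endpoints accordingly and apply \eqref{eq:compare}. The resulting class differs from the one in $\Psi$ by $\tau(z,g)$. By \eqref{eq:cocycle}, dropping this term and truncating at $C_2D$ cost $O(\log D)$ plus a bounded number of depths of uniform points. Lemma~\ref{lem:depth} now gives \eqref{eq:Psi}.

We have $y_1a_{s_1}=zn^-(g)a_w$ with $w=s_1-Du\in D\cW$, and $\Psi$ is a function of $(z,z',y_2)$ alone. Condition on $y_2$ and apply Proposition~\ref{prop:cut} to $F=k^0_x(\cdot,y_2a_{s_2})$. By \eqref{eq:k0},
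\[
|\E[Z_0\Psi]|\ll D\cdot D^{2r+2}\cdot D^{-B}=D^{-2}.
\]
Together with \eqref{eq:Psi}, this gives $|\langle Z_0,\Phi_v\rangle|\ll\|Z_0\|_2\log D+D^{-2}\ll\cE$.
\end{proof}

\section{Reconnecting geodesics}\label{sec:exchange}

\subsection{The exchange map}

Let $\Omega$ be the open set of $h\in G$ such that both $h$ and $h^{-1}$ lie in the big cell. For $h\in\Omega$, put
\[
h'=n^-(h)^{-1}\,h\,n^-(h^{-1}),\qquad\varsigma(h)=\bigl(\sigma(h),\sigma(h^{-1})\bigr)\in\fa^2 .
\]
For $\xi=(\xi_1,\xi_2)\in\fa^2$ write $\hat\xi=(0,\xi_1,0,\xi_2)$. For $x=(s_1,t_1,s_2,t_2)$ write $x^*=(s_1,t_2,s_2,t_1)$.

\begin{lemma}\label{lem:exchange}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.4em]
\item The map $h\mapsto h'$ is a smooth involution of $\Omega$, and $n^-(h')=n^-(h)^{-1}$.
\item For $x\in D\cU$ and $h$ in a fixed compact subset of $\Omega$,
\[
\Phi^x(y,h)=\Phi^{x^*+\hat\varsigma(h)}\bigl(yn^-(h),h'\bigr)+O(e^{-cD}).
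\]
\item For each $\xi\in\fa^2$ there is $\psi\in C_c^\infty(\Omega)$ with $\int\psi=0$ and $\int\varsigma\,\psi=\xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
The element $hn^-(h^{-1})$ is the inverse of $n^-(h^{-1})^{-1}h^{-1}$, so it lies in $M\exp(\fa)N^+$. Thus $h'$ is in the big cell and $n^-(h')=n^-(h)^{-1}$. Since $(h')^{-1}=(h^{-1})'$, the same holds for the inverses, and $h''=h$ follows. This proves (i).

For (ii), let $y=\Gamma g$. The two new frames are $gn^-(h)$ and $gn^-(h)h'=ghn^-(h^{-1})$. As $N^-$ is contracted, the new initial points are within $O(e^{-cD})$ of $ga_{-s_1}o$ and $gha_{-s_2}o$. The new terminal points are
\begin{align*}
gn^-(h)\,a_{t_2+\sigma(h)}o&=gh\,n^+(h)^{-1}a_{t_2}o,\\
ghn^-(h^{-1})\,a_{t_1+\sigma(h^{-1})}o&=g\,n^+(h^{-1})^{-1}a_{t_1}o .
\end{align*}
They are within $O(e^{-cD})$ of $gha_{t_2}o$ and $ga_{t_1}o$. Now use \eqref{eq:symmetry} and the Lipschitz property of $\Phi$.

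For (iii), it suffices to show that $\varsigma(\Omega)$ lies in no affine hyperplane. We have $\varsigma(a_v)=(v,-v)$ for all $v\in\fa$. For a simple root $\alpha'$, let $H_{\alpha'}$ be its coroot and consider the associated homomorphism $\SL_2(\R)\to G$. If $h$ is the image of a rotation by an angle $\vartheta\in(0,\pi/2)$, then $\varsigma(h)=\log(\cos\vartheta)\,(H_{\alpha'},H_{\alpha'})$. These vectors, which include $0$, span $\fa^2$.
\end{proof}

\begin{proposition}\label{prop:drift}
Fix a real function $f\in C_c^\infty(\cU)$ and $\xi\in\fa^2$. Then
\[
\int f(x)\,(\partial_\xi\Lambda)(Dv(x))\dd x=O(\cE).
\]
\end{proposition}

\begin{proof}
Take $\psi$ from Lemma~\ref{lem:exchange}(iii). We evaluate
\[
I=D^{-4r}\int f(x^*/D)\int_Y\int_G\theta(y)\psi(h)\,\Phi^x(y,h)\dd h\dd\mu(y)\dd x
\]
in two ways. Since $\cU^*=\cU$ and $\int\psi=0$, Proposition~\ref{prop:cross} gives $I=O(\cE)$.

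Next apply Lemma~\ref{lem:exchange}(ii), and pass to the variables $x'=x^*+\hat\varsigma(h)$, $y'=yn^-(h)$ and $h'$. For fixed $h$, the first two substitutions preserve measure. By Lemma~\ref{lem:exchange}(i), the new weight is $\theta(y'n^-(h'))\,b_{x'}(h')$, where
\[
b_{x'}(h')\dd h'=f\bigl((x'-\hat\varsigma(h))/D\bigr)\psi(h)\dd h .
\]
These functions have bounded derivatives and support in a fixed compact set. Since $D$ is large, they vanish unless $x'\in D\cU$. Proposition~\ref{prop:cross} therefore gives
\[
I=\bar\theta D^{-4r}\int\Bigl(\int f\bigl((x-\hat\varsigma(h))/D\bigr)\psi(h)\dd h\Bigr)\Lambda(v(x))\dd x+O(\cE).
\]
By Taylor's formula, the inner integral is $-D^{-1}(\partial_{\hat\xi}f)(x/D)+O(D^{-2})$. The remainder contributes $O(RD^{-2})$, because $0\le\Lambda\ll R$. Integrating by parts and rescaling, we obtain
\[
I=\bar\theta\int f(x)(\partial_\xi\Lambda)(Dv(x))\dd x+O(\cE).
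\]
The two evaluations and $\bar\theta\ge1/2$ prove the proposition.
\end{proof}

\subsection{Integration over scales}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Fix a smooth probability density $\rho$ with compact support in $\cU$, and put
\[
J(D)=\int\rho(x)\Lambda(Dv(x))\dd x .
\]
Write $v(x)=\sum_ic_i(x)\xi_i$ in a basis $(\xi_i)$ of $\fa^2$. By Proposition~\ref{prop:drift},
\[
J'(D)=\sum_i\int\rho(x)c_i(x)\,(\partial_{\xi_i}\Lambda)(Dv(x))\dd x=O(\cE).
\]
Put $D_0=(V^{1/2}\log V)^{1/r}$. For $D\ge D_0$ use the cutoff
\[
\varepsilon=\varepsilon_0(D/D_0)^{-1/d_G},
\]
where $\varepsilon_0$ is a small constant. The condition $\varepsilon^{-d_G}\le D^2$ holds once $V_*$ is large in terms of $\varepsilon_0$. Since $r\ge2$,
\begin{align*}
\int_{D_0}^\infty\cE\dd D&\ll\varepsilon_0^{-d_G/2}V^{1/2}D_0^{1-r}\log D_0+\varepsilon_0^{\delta/2}R+R/D_0\\
&\ll\varepsilon_0^{-d_G/2}D_0+\bigl(\varepsilon_0^{\delta/2}+D_0^{-1}\bigr)R,
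\end{align*}
with constants independent of $\varepsilon_0$. Lemma~\ref{lem:Lambda} gives $J(D_0)\ll D_0$ and $\liminf_{D\to\infty}J(D)\ge R/2-O(\log V)$. Therefore
\[
R\ll\varepsilon_0^{-d_G/2}D_0+\bigl(\varepsilon_0^{\delta/2}+D_0^{-1}\bigr)R .
\]
Choose $\varepsilon_0$ small and then $V_*$ large, so that the last term can be absorbed on the left. We conclude that $\log|A|\ll R\ll D_0$. This applies to every finite quotient $A$ of the finitely generated group $H_1(\Gamma;\Z)$, and the theorem follows.
\end{proof}

\section{Congruence subgroups}\label{sec:congruence}

We now prove Theorem~\ref{thm:sharp}. The condition $2r>n+1$ implies $r\ge2$. Let $G$ be the product of the adjoint groups of the noncompact factors $\bH(k_v)$, $v\mid\infty$. Each $\Gamma_U$ maps to a lattice in $G$ with kernel of order at most $n$. These lattices have a uniform spectral gap \cite{Cl}. Thus, for fixed $U$ and every proper open subgroup $U_1<U$, Theorem~\ref{thm:gap} gives
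\begin{equation}\label{eq:index}
\log|H_1(\Gamma_{U_1};\Z)|\ll_U[U:U_1]^{1/(2r)}\bigl(\log[U:U_1]\bigr)^{1/r}.
\end{equation}

Put $\overline H=\bH(\mathbb A_f)$. By strong approximation, the arithmetic completion $\widehat H$ of $\bH(k)$ fits into an exact sequence
\[
1\to\mathcal C\to\widehat H\to\overline H\to1,
\]
where $\mathcal C$ is the congruence kernel. The preimage of $U$ is the profinite completion $\widehat\Gamma_U$. The group $\overline H$ acts by conjugation on the discrete group
\[
\cH=\operatorname{Hom}_{\rm cont}(\mathcal C,\mathbb Q/\Z).
\]
Let $k'$ be the least extension of $k$ over which $\bH$ is an inner form, and let $\mathcal P$ be the set of primes of $k$ that split completely in $k'$. We use two results of Prasad and Rapinchuk.

\begin{enumerate}[label=(\alph*),leftmargin=2.4em]
\item The group $\cH^{\overline H}$ is finite \cite[\S\S3.3--3.6]{PR10}.
\item Assume the Margulis--Platonov conjecture for $\bH(k)$. Let $S$ be a set of places that contains the archimedean ones and all but finitely many elements of $\mathcal P$, and contains no finite place at which $\bH$ is anisotropic. Then every finite-index subgroup of an $S$-arithmetic group is an $S$-congruence subgroup. This is a case of their theorem on generalized arithmetic progressions \cite{PR15}; see also \cite{Ra}.
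\end{enumerate}

Let $\cH_U\subset\cH$ consist of the restrictions of characters of $\widehat\Gamma_U$. It is fixed by $U$, and $|\cH_U|\le|H_1(\Gamma_U;\Z)|$. Every $\phi\in\cH$ lies in some $\cH_U$. Indeed, choose an open normal subgroup $O$ of some $\widehat\Gamma_{U_0}$ with $O\cap\mathcal C\subset\ker\phi$, and extend $\phi$ to $O\mathcal C$ trivially on $O$.

\begin{lemma}\label{lem:local}
Each $\phi\in\cH$ is fixed by $\bH(k_\fp)$ for all but finitely many $\fp\in\mathcal P$.
\end{lemma}

\begin{proof}
Let $\phi\in\cH_U$, with $U=\prod U_\fp$. After discarding finitely many primes, we may assume that $\bH(k_\fp)=\SL_n(k_\fp)$, that $U_\fp$ is the stabilizer of a vertex of the building, and that the norm $q$ of $\fp$ is large and prime to the order of $\phi$.

Let $U'$ be the stabilizer of an adjacent vertex, and let $U''$ be the kernel of $U'\to\SL_n(\mathbb F_q)$. Then $U''\subset U_\fp$. The groups $U_\fp$ and $U'$ have equal Haar measure, so $[U_\fp:U'']=|\SL_n(\mathbb F_q)|<q^{n^2-1}$. Let $U_1$ be obtained from $U$ by replacing $U_\fp$ with $U''$. Then $\phi\in\cH_{U_1}$, and $U'$ acts on $\cH_{U_1}$ through the perfect group $\SL_n(\mathbb F_q)$.

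Suppose that $U'$ does not fix $\phi$. By perfectness, it acts nontrivially on a composition factor of the module generated by $\phi$. This factor is a representation of $\SL_n(\mathbb F_q)$ in characteristic prime to $q$, so its dimension is at least $(q^{n-1}-1)/2$ \cite{LS}. Now \eqref{eq:index} gives
\[
q^{n-1}\ll_U q^{(n^2-1)/(2r)}(\log q)^{1/r}.
\]
Since $2r>n+1$, this fails for large $q$. Hence $\phi$ is fixed by $U_\fp$ and $U'$, and these generate $\SL_n(k_\fp)$.
\end{proof}

The next step is a commutator argument of a kind familiar from the congruence subgroup problem.

\begin{lemma}\label{lem:central}
The group $\overline H$ acts trivially on $\cH$.
\end{lemma}

\begin{proof}
Let $\phi\in\cH$. By Lemma~\ref{lem:local}, there is a cofinite set $T\subset\mathcal P$ such that, for $\fp\in T$, the group $\bH(k_\fp)$ is $\SL_n(k_\fp)$ and fixes $\phi$. Write $\overline H=\overline H_T\times\overline H^T$ for the restricted products over the primes inside and outside $T$. The stabilizer of $\phi$ is open, so it contains $\overline H_T$. Being normal, $\overline H_T$ fixes all translates of $\phi$.

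Let $E$ and $Q$ be the quotients of $\widehat H$ and $\mathcal C$ by the intersection of the kernels of these translates. Let $E_T,E^T\subset E$ be the preimages of the two factors. Then $Q$ is compact and central in $E_T$. Let $E'$ be the closure of $[E_T,E_T]$. For $x\in E^T$, the map $y\mapsto[x,y]$ is a homomorphism from $E_T$ to the abelian group $Q$. Hence $E^T$ centralizes $E'$. It now suffices to prove that $Q\subset E'$, since then $Q$ is central in $E=E_TE^T$, and $\phi$ is fixed.

As $\overline H_T$ is topologically perfect, $E'$ maps onto it. So $E/E'$ is an extension of $\overline H^T$ by the profinite group $Q_1=Q/(Q\cap E')$, and $\bH(k)$ is dense in $E/E'$. Let $O$ be any compact open subgroup of $E/E'$. Its preimage in $\bH(k)$ has finite index in an $S$-arithmetic group, where $S$ consists of $T$ and the archimedean places. By (b), this preimage contains $\bH(k)\cap U^T$ for some compact open $U^T<\overline H^T$. By density, $O$ contains the full preimage of $U^T$, and in particular $Q_1$. Since $O$ was arbitrary, $Q_1$ is trivial.
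\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
By Lemma~\ref{lem:central} and (a), the group $\cH$ is finite, and hence so is its dual $\mathcal C^\ab$. The group $H_1(\Gamma_U;\Z)$ is finite, so it equals $\widehat\Gamma_U^\ab$. The exact sequence
\[
\mathcal C^\ab\to H_1(\Gamma_U;\Z)\to U^\ab\to0
\]
gives the two inequalities, with $C_\bH=|\mathcal C^\ab|$.

A principal congruence subgroup corresponds to $U=\prod U_\fp(\fp^{j_\fp})$. For all but finitely many $\fp$, the group $U_\fp$ and its Lie algebra over the residue field are perfect. For these primes and $j\ge1$, the closed commutator subgroup of $U_\fp(\fp^j)$ is $U_\fp(\fp^{2j})$. Thus
\[
|U_\fp(\fp^j)^\ab|=q^{j(n^2-1)},\qquad[U_\fp:U_\fp(\fp^j)]=q^{j(n^2-1)}\bigl(1+O(q^{-2})\bigr).
\]
At each of the remaining primes, the exponential map shows that both quantities are comparable to $q^{j(n^2-1)}$. Since $\sum_\fp q^{-2}$ converges, $|U^\ab|$ is comparable to the index of $U$ in $\prod U_\fp$. By strong approximation, this index is comparable to the covolume of $\Gamma_U$.
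\end{proof}

\end{document}
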